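\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\So}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Diff}{\mathrm{Diff}}

\title[Involutions and commutators of circle diffeomorphisms]{Involutions and commutators in the groups of diffeomorphisms of the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how many involutions are needed to express every orientation preserving $C^r$ diffeomorphism of the circle: three if $r\leq1$, and four if $r\geq3$, the smooth and real-analytic cases included. The same numbers serve for arbitrary non-trivial conjugacy classes. We also prove that every such diffeomorphism is a single commutator. For $r=2$ the results for $r\geq 3$ hold in the commutator subgroup.
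\end{abstract}
\maketitle

\section{Introduction}\label{S: intro}

An \emph{involution} in a group is an element whose square is the identity, and it is \emph{proper} if it is not itself the identity. An element is \emph{reversible} when it is conjugate to its inverse, and \emph{strongly reversible} when it is a composite of two involutions. Gill, O'Farrell and Short \cite{GOS} classified the strongly reversible homeomorphisms of the circle, and deduced that three orientation preserving involutions suffice to express any orientation preserving circle homeomorphism. Diffeomorphisms of the line were treated by O'Farrell and Short \cite{OS}. Here we find the sharp form of the three involutions theorem for diffeomorphisms of the circle, and we extend it from involutions to arbitrary conjugacy classes.

Let $\So=\R/\mathbb{Z}$. For $r$ in the ordered set $\{0,1,2,\dots,\infty,\omega\}$, let $\D^r$ be the group of orientation preserving $C^r$ diffeomorphisms of $\So$. Thus $\D^0$ consists of homeomorphisms and $\D^\omega$ of real-analytic maps. We write $C(f)$ for the conjugacy class of $f$ in $\D^r$, and $f\sim g$ when $g\in C(f)$. The next theorem is proven in \S\ref{S: final}.

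\begin{theorem}\label{T: inv}
If $r\leq1$ then every element of $\D^r$ is a composite of three involutions of $\D^r$. If $r\geq3$ then every element of $\D^r$ is a composite of four involutions of $\D^r$, and three suffice for the elements without fixed points.
\end{theorem}

The case $r=0$ is \cite[Theorem 1.2]{GOS}. By \cite[Theorem 1.1]{GOS}, a strongly reversible element of $\D^0$ is an involution or has a fixed point, so the number three cannot be lowered. Nor can the number four. Call $h$ a \emph{north--south map} if it has exactly two fixed points, one attracting and one repelling. We prove the following in \S\ref{S: rigid}.

\begin{theorem}\label{T: rigid}
Let $f$ be a reversible element of $\D^2$ with a fixed point. If $f$ is a composite of three proper involutions of $\D^2$, then $f$ is a north--south map. The time-one map of the analytic vector field $\sin(4\pi x)\,\partial_x$ is not a composite of three or fewer involutions of $\D^2$.
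\end{theorem}

The proper involutions form a single conjugacy class, and it turns out that no classes require more factors than this one. The next two theorems are also proven in \S\ref{S: final}.

\begin{theorem}\label{T: classes}
Let $N=3$ if $r\leq1$, and $N=4$ if $r\geq3$. The product of any $N$ non-trivial conjugacy classes of $\D^r$ contains every element of $\D^r$ other than, possibly, the identity. In neither case can $N$ be reduced.
\end{theorem}

Ulam and von Neumann showed that each element of $\D^0$ is a product of at most $23$ conjugates of any given non-trivial element and its inverse, and Ulam asked for the best bound. See \cite{GL} for the history and for later work, and \cite{Ts09} for diffeomorphism groups. Theorem~\ref{T: classes} shows that the best bound for the circle is three.

The M\"obius group $\mathrm{PSL}_2(\R)$ acts analytically on $\So$, and its hyperbolic elements are north--south maps.

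\begin{theorem}\label{T: comm}
Let $r\neq2$, and let $h$ be a hyperbolic M\"obius map. Then $\D^r=C(h)C(h)$. In particular, every element of $\D^r$ is a commutator.
\end{theorem}

Eisenbud, Hirsch and Neumann \cite{EHN} proved that every element of $\D^0$ is a commutator. For $\D^\infty$, Herman's linearisation theorem \cite{He} gives two commutators. Whether one is enough is asked in the problem list \cite{NY}, and Theorem~\ref{T: comm} answers that question.

Theorems~\ref{T: inv}, \ref{T: classes} and \ref{T: comm} all come from one result about products of two classes.

\begin{theorem}\label{T: two}
Let $k$ and $f$ be non-trivial elements of $\D^r$, and let $h\in\D^r$ be a north--south map. Then $h\in C(k)C(f)$ in each of the following cases:
\begin{enumerate}
\item[(i)] $r\leq1$, and $h$ is a M\"obius map;
\item[(ii)] $r\geq3$, $f$ has infinite order, and $k$ is a north--south map;
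\item[(iii)] $r\geq3$, $f$ has infinite order and no fixed point, and $k$ is an involution.
\end{enumerate}
Cases \textup{(ii)} and \textup{(iii)} also hold for $r=2$ if $h^{-1}kf$ lies in the commutator subgroup of $\D^2$.
\end{theorem}

Each of the conclusions above, if true for $r=2$, would make $\D^2$ perfect. That is a long-standing open problem (see \cite{EM}), which we do not solve. We prove instead that the assertions made for $r\geq3$ in Theorems~\ref{T: inv}, \ref{T: classes} and \ref{T: comm} hold for $r=2$ when the given elements and classes lie in the commutator subgroup.

The paper is arranged as follows. Section~\ref{S: conj} collects standard material, and \S\ref{S: rigid} contains the obstruction. Theorem~\ref{T: two} is proven in \S\ref{S: low} for $r\leq1$, in \S\ref{S: smooth} for $2\leq r\leq\infty$, and in \S\ref{S: analytic} for $r=\omega$. The remaining theorems are deduced in \S\ref{S: final}.

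\section{Conjugacy and commutators}\label{S: conj}

An element of finite order in $\D^r$ is conjugate in $\D^r$ to a rotation, by averaging, and an element of infinite order has an infinite orbit. All north--south maps are conjugate in $\D^0$. We write $T(x)=x+1$ and $[a,b]=aba^{-1}b^{-1}$.

\begin{lemma}\label{L: mobius}
Let $h$ be a hyperbolic M\"obius map, and let $k$ and $f$ be non-trivial elements of finite order in $\D^r$. Then $h\in C(k)C(f)$ and $f\in C(h)C(h)$.
\end{lemma}
\begin{proof}
Represent $k$ and $f$ by rotation matrices with angles $\alpha,\beta\in(0,\pi)$, and conjugate the second by $\mathrm{diag}(t,t^{-1})$. The product has trace $2\cos\alpha\cos\beta-(t^2+t^{-2})\sin\alpha\sin\beta$, which takes every value less than $-2$. This proves the first assertion. In particular, $h$ is a composite of two involutions, so $h\sim h^{-1}$.

If $h=\mathrm{diag}(\lambda,\lambda^{-1})$ and $u=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, then $[h,u]$ has trace $2-bc(\lambda-\lambda^{-1})^2$, which takes every real value. Conjugating $u$ by $\mathrm{diag}(1,-1)$ reverses the sense of rotation of an elliptic $[h,u]$. Hence every elliptic class contains some $[h,u]$.
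\end{proof}

For the rest of this section $r\leq\infty$. For an open set $U$, let $\D^r(U)$ consist of the elements of $\D^r$ whose support is a compact subset of $U$. The next lemma is a form of the rolling-up device used by Mather \cite{Ma}.

\begin{lemma}\label{L: tele}
Let $F\in\D^r$, and let $U$ be an open arc such that $U,F(U),\dots,F^m(U)$ are disjoint. If $u_0,\dots,u_m\in\D^r(U)$ and $u_m\cdots u_1u_0=1$, then
\[
F\prod_{j=0}^mF^ju_jF^{-j}=vFv^{-1},\quad\text{where}\quad v=\prod_{j=1}^mF^j(u_{j-1}\cdots u_0)F^{-j}.
\]
\end{lemma}
\begin{proof}
Call the left-hand side $F_1$. On $F^j(U)$, for $0\leq j\leq m$, both $F_1v$ and $vF$ equal $F^{j+1}(u_j\cdots u_0)F^{-j}$. Elsewhere both equal $F$.
\end{proof}

\begin{lemma}\label{L: basin}
Let $g,h\in\D^r$ be north--south maps whose germs at their repelling points are conjugate by an increasing $C^r$ germ. If $V$ is an open arc containing the attracting point of $g$, then $ge\sim h$ for some $e\in\D^r(V)$.
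\end{lemma}
\begin{proof}
By the formula $\phi=g^n\phi h^{-n}$, the local conjugacy $\phi$ extends to a diffeomorphism from the complement of the attracting point of $h$ to the complement of that of $g$, with $\phi h=g\phi$. Choose a compact arc $K$ such that $\phi(K)$ is a neighbourhood of $\So\setminus V$, and choose $\psi\in\D^r$ equal to $\phi$ on $K\cup h(K)$. Then $e=g^{-1}\psi h\psi^{-1}$ is the identity on $\phi(K)$.
\end{proof}

We use the theorem of Mather \cite{Ma} and Thurston \cite{Th} that the group $\Diff^r_c(\R)$ of compactly supported $C^r$ diffeomorphisms of $\R$ is perfect for $3\leq r\leq\infty$. The reduction to two commutators below is that of Burago, Ivanov and Polterovich \cite{BIP} and Tsuboi \cite{Ts08}.

\begin{lemma}\label{L: twocomm}
Let $2\leq r\leq\infty$, let $V$ be a proper open arc, and let $e\in\D^r(V)$. If $r=2$, suppose that $e$ lies in the commutator subgroup of $\D^2$. Then $e$ is a product of two commutators of $\D^r(V)$.
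\end{lemma}
\begin{proof}
We first show that $e$ is a product of commutators of $\D^r(V)$. Only $r=2$ needs comment. Let $H$ be the abelianisation of $\Diff^2_c(\R)$. Conjugation by any increasing $C^2$ diffeomorphism of $\R$ acts trivially on $H$. Given a lift $F$ of an element of $\D^2$, choose a $C^2$ diffeomorphism $A$ of $\R$ equal to the identity near $-\infty$ and to $F$ near $+\infty$. Let $\Phi(F)\in H$ be the class of the compactly supported map $[A^{-1},T]$. This does not depend on $A$, and $\Phi$ is a homomorphism because $[(AB)^{-1},T]=B^{-1}[A^{-1},T]B\,[B^{-1},T]$. Also $\Phi(T)=0$, since in that case $A$ can be chosen smooth. So $\Phi$ descends to $\D^2$, and $\Phi(e)=0$. Regard $V$ as an interval in $\R$. Taking $A=\prod_{j\geq0}T^jeT^{-j}$ shows that $\Phi(e)$ is the class of $e^{-1}$. Thus $e$ is a product of commutators of $\Diff^2_c(\R)$. A conjugation that is the identity on the support of $e$ brings all their entries into $\D^2(V)$.

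Now write $e=c_1\cdots c_m$, where the $c_j$ are commutators of $\D^r(U)$ and $\overline U\subset V$. Choose $F\in\D^r(V)$ such that $U,\dots,F^m(U)$ are disjoint. The product $c=\prod_{j\geq1}F^jc_j^{-1}F^{-j}$ is a single commutator, and Lemma~\ref{L: tele} gives $ec=[F^{-1},v]$ with $v\in\D^r(V)$.
\end{proof}

\section{Proof of Theorem~\ref{T: rigid}}\label{S: rigid}

Suppose that $A_1,B_1,A_2,B_2$ are lifts of elements of $\D^0$, and that $[A_1,B_1][A_2,B_2]=T^e$. They define an action on $\So$ of the genus two surface group, with Euler number $\pm e$. The Milnor--Wood inequality \cite{Wo} says that $|e|\leq2$. By theorems of Matsumoto \cite{Mt} and Ghys \cite{Gh}, if $|e|=2$ and the action is by $C^2$ diffeomorphisms, then it is topologically conjugate to a faithful action as a cocompact Fuchsian group. Every non-trivial element then acts as a north--south map.

\begin{proof}[Proof of Theorem~\ref{T: rigid}]
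Let $F$ be the lift of $f$ that has fixed points. Lift the three proper involutions to maps $s_i$ with $s_i^2=T$, so that $s_1s_2s_3=T^jF$ for an integer $j$. With $A=s_1s_2$ and $B=s_3s_2$ we have
\[
[A,B]=(s_1s_2s_3)^2T^{-3}=T^{2j-3}F^2.
\]
Let $R$ be a lift of an element of $\D^2$ that conjugates $f$ to $f^{-1}$. Then $RFR^{-1}=F^{-1}$, since both are lifts of $f^{-1}$ with fixed points. Therefore
\[
[A,B]\,[RAR^{-1},RBR^{-1}]=T^{4j-6}.
\]
As $4j-6\equiv2\pmod4$, the Euler number is $\pm2$. Hence $f^2$ is a north--south map, and so is $f$, because it has a fixed point.

The time-one map of $\sin(4\pi x)\,\partial_x$ has four fixed points, alternately attracting and repelling, and it is reversed by $x\mapsto x+\frac14$. So it is not a composite of three proper involutions. It is not an involution. Finally, a proper involution reversing it would shift the four fixed points by two places, and would therefore send attracting points to attracting points, which is impossible.
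\end{proof}

\section{Proof of Theorem~\ref{T: two} for $r\leq1$}\label{S: low}

\begin{lemma}\label{L: pingpong}
Let $r\leq\infty$, let $k,f\in\D^r$ with $k\neq1$ and $f^2\neq1$, and let $h\in\D^r$ be a north--south map. After replacing $k$ and $f$ by conjugates, we can arrange that $g=kf$ is a north--south map with the same germs as $h$ at its fixed points, up to conjugacy, and that $f$ sends the attracting point of $g$ to a point not fixed by $g$.
\end{lemma}
\begin{proof}
Choose an open arc $X$ such that $Y=f^{-1}(X)$, $X$ and $f(X)$ have disjoint closures. Some closed arc is disjoint from its image under $k$, so after conjugating $k$ we have $k(\So\setminus X)\subset X$. Then $kf$ maps $\So\setminus Y$ into $X$, and $kf(Y)\supset\overline Y$.

Now replace $f$ by $v^{-1}fv$, where $v\in\D^r(Y\cup f(X))$. The new product still maps $\So\setminus Y$ into $X$. It equals $kfv$ on $Y$, and $kv^{-1}f$ on $X$. We can therefore choose $v$ so that the product has one fixed point in $Y$ and one in $X$, with the required germs. The second of these is sent into $f(X)$ by $v^{-1}fv$.
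\end{proof}

The next proof rests on the observation, familiar from Mather's work in low regularity, that spreading a diffeomorphism over many small intervals reduces its $C^1$ size.

\begin{proof}[Proof of Theorem~\ref{T: two} (i)]
If $k$ and $f$ are both involutions, use Lemma~\ref{L: mobius}. Otherwise, since $C(k)C(f)=C(f)C(k)$, we may assume that $f^2\neq1$ and apply Lemma~\ref{L: pingpong}. This settles the case $r=0$, so let $r=1$.

Choose an arc $V$ about the attracting point of $g$ so small that the closure of $U=f(V)$ is disjoint from $V$ and from its own image under $g$. Take $e$ from Lemma~\ref{L: basin}, and put $e_1=fe^{-1}f^{-1}\in\D^1(U)$. Then $f_1=e_1^{-1}fe_1=fee_1$, so $kf_1=(ge)e_1$. The attracting point of $ge$ lies in $V$, and $f_1(V)=U$. After conjugating everything we may assume that $ge=h$.

Identify the complement of the repelling point of $h$ with $\R$ so that $h(t)=\lambda t$, where $0<\lambda<1$. The intervals $h^j(U)$, $j\geq0$, are disjoint and tend to $0$. For a compactly supported diffeomorphism $u$ of $\R$ let $\|u\|=\sup|\log u'|$, a quantity unchanged by conjugation by $h$. With $k_1=k$ and $z=f_1(0)\in U$, we have the case $n=1$ of
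\begin{equation}\label{E: induct}
k_nf_n=he_n,\qquad e_n\in\D^1(U),\qquad f_n(0)=z.
\end{equation}

Assume \eqref{E: induct}, and let $E_s=(1-s)e_n+s\,\id$ for $0\leq s\leq1$. Then $\|E_s\|\leq\|e_n\|$. For large integers $J$ and $N$, put $u_0=e_n$, put $u_j=1$ for $1\leq j\leq J$, and put $u_{J+j}=E_{j/N}E_{(j-1)/N}^{-1}$ for $1\leq j\leq N$. Let $w=\prod_{j\geq1}h^ju_jh^{-j}$. By Lemma~\ref{L: tele},
\[
he_nw=v_nhv_n^{-1},
\]
where $\|v_n\|\leq\|e_n\|$, and $v_n$ is the identity on $U$ and near $0$. The norm $\|w\|$ tends to $0$ as $N\to\infty$, and the support of $w$ shrinks to $0$ as $J\to\infty$. Since $\log f_n'$ is continuous at $0$, we can choose $N$ and $J$ so that $e_{n+1}=f_nw^{-1}f_n^{-1}$ lies in $\D^1(U)$ and $\|e_{n+1}\|\leq2^{-n}$. Now $e_{n+1}^{-1}f_ne_{n+1}=f_nwe_{n+1}$, and $e_{n+1}$ commutes with $v_n$. Hence \eqref{E: induct} holds at stage $n+1$ with
\[
k_{n+1}=v_n^{-1}k_nv_n,\qquad f_{n+1}=(e_{n+1}v_n)^{-1}f_n(e_{n+1}v_n).
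\]

Each of the sequences $x_n=v_n$ and $x_n=e_{n+1}v_n$ is supported in a fixed bounded interval and satisfies $\sum\|x_n\|<\infty$. For each $j$, the maps $x_{j+1}\cdots x_n$ therefore converge uniformly as $n\to\infty$. So does
\[
\log(x_1\cdots x_n)'=\sum_{j\leq n}(\log x_j')\circ x_{j+1}\cdots x_n.
\]
Thus $x_1\cdots x_n$ converges to an element of $\D^1$. It follows that $k_n$ and $f_n$ converge to conjugates of $k$ and $f$, whose product is $h$.
\end{proof}

\section{Proof of Theorem~\ref{T: two} for $2\leq r\leq\infty$}\label{S: smooth}

We first place the two fixed points of $kf$ on one orbit of $f$. This allows a perturbation near one fixed point to be traded for a perturbation near the other. Cases (ii) and (iii) of the theorem are unaffected if $k$, $f$ and $h$ are all inverted. The involution in the next lemma is a variant of the one in \cite[\S4]{GOS}.

\begin{lemma}\label{L: link}
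In cases \textup{(ii)} and \textup{(iii)}, after inverting $k$ and $f$ if necessary, there is a conjugate $k_0$ of $k$ in $\D^0$ such that $k_0f$ is a north--south map whose fixed points are $p_0$ and $f^n(p_0)$, where $|n|\geq2$ and the $f$-orbit of $p_0$ is infinite.
\end{lemma}
\begin{proof}
We use the following interpolation. Let $m$ and $M$ be continuous increasing functions on $[s,t]$, with $m<M$ on $(s,t)$. Let $u<v$ satisfy $m(s)\leq u\leq M(s)$ and $m(t)\leq v\leq M(t)$. Then some increasing homeomorphism from $[s,t]$ to $[u,v]$ lies strictly between $m$ and $M$ on $(s,t)$. Indeed, take $(1-\lambda)\max(m,u)+\lambda\min(M,v)$, with $\lambda$ increasing from $0$ to $1$.

Suppose that $f$ has no fixed point, and let $F$ be the lift with $\id<F<T$. After inverting if necessary, $F^2<T$ somewhere. Choose $x$ with an infinite orbit and with $F^2(x)<x+1$. This is possible because either $F^2<T$ everywhere, or else $F^2=T$ somewhere and all points where $F^2<T$ have infinite orbits. Let $l\geq3$ be least such that $F^l(x)>x+1$, and put $y=F^l(x)-1$. Then $x<y<F(x)$. Moreover,
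\[
F^2<T\quad\text{on }[y,F(x)].
\]
To see this when $F^2=T$ somewhere, note that $F$ carries each component of $\{F^2<T\}$ to a later component, while $F^2T^{-1}$ preserves each component. So $l=3$, and $y$ and $F(x)$ lie in the same component.

In case (iii), choose an increasing homeomorphism $s$ from $[x,F(x)]$ to $[F(x),x+1]$ with $s(y)=F(y)$ and
\[
s<\min(F,TF^{-1})\ \text{ on }(x,y),\qquad F<s<TF^{-1}\ \text{ on }(y,F(x)).
\]
Let $L=s$ on $[x,F(x)]$ and $L=Ts^{-1}$ on $[F(x),x+1]$. This defines a lift of a proper involution $k_0$. Since $Fs<T$ on $[x,F(x))$, we have $L>F$ on $[F(x),x+1)$. Thus $L<F$ on $(x,y)$ and $L>F$ on $(y,x+1)$. So $L^{-1}F$, which is a lift of $k_0f$, defines a north--south map with fixed points $x$ and $y$.

In case (ii) we need a lift $F$ and points $x<y<F(y)<x+1$ such that $F>\id$ on $[x,F(y)]$, the orbit of $x$ is infinite, and $y\equiv F^l(x)\pmod1$ for some $l\geq2$. If $f$ has no fixed point, the points above will do. Otherwise let $F$ be the lift with fixed points. After inverting if necessary, choose $x$ with $F(x)>x$, and let $y=F^2(x)$.

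Now choose $\alpha$ and $\beta$ with $F(y)<\alpha<\beta<x+1$ such that $F>\id$ on $[y,\alpha]\cup[\beta,x+1]$. Choose a lift $L$ of a homeomorphism that agrees with $F$ at $x$ and $y$, fixes $\alpha$ and $\beta$, and satisfies
\begin{gather*}
L>F\ \text{ on }(x,y),\qquad L<\min(F,\id)\ \text{ on }(\alpha,\beta),\\
\id<L<F\ \text{ on }(y,\alpha)\cup(\beta,x+1).
\end{gather*}
Then $L^{-1}$ defines a north--south map $k_0$, and $L^{-1}F$ defines a north--south map with fixed points $x$ and $y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T: two} (ii) and (iii) for $2\leq r\leq\infty$]
\emph{Step 1: a normal form.} Apply Lemma~\ref{L: link}. Changing the sign of $n$ if necessary, let $p_0$ be the repelling point. Choose a small open arc $Y$ about $p_0$ such that the arcs $f^j(Y)$, $|j|\leq|n|+1$, have disjoint closures. Put $X=f^n(Y)$, and let $\gamma\colon Y\to X$ be the restriction of $f^n$. If $Y$ is small enough, then $g=k_0f$ has the following properties:
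\begin{itemize}
\item $g(Y)\supset\overline Y$ and $g(\overline X)\subset X$;
\item $g$ has no fixed point outside $X\cup Y$;
\item each of $f(\overline X)$ and $f(\overline Y)$ is disjoint from its image under $g$.
\end{itemize}
These properties are open in the uniform topology. We approximate the homeomorphism that conjugates $k$ to $k_0$ by a smooth diffeomorphism, and so, after conjugating $k$ in $\D^r$, we may assume that they hold for $g=kf$.

Let $u\in\D^r(X\cup Y)$ and $v=fuf^{-1}$. Replacing $f$ by $vfv^{-1}=fuv^{-1}$ replaces $g$ by $guv^{-1}$, which equals $gu$ on $X\cup Y$ and has no fixed point elsewhere. Since $|n|\geq2$, the support of $v$ misses $X\cup Y$, so neither $\gamma$ nor the arcs $f^j(Y)$ change. We are thus free to alter $g$ inside $X$ and $Y$.

Identify the arc $\gamma^{-1}(g(X))\subset Y$ with $\R$ by an increasing $C^r$ chart. In this chart write $g_-=g$ and $g_+=\gamma^{-1}g\gamma$. By the freedom just described, we can arrange the following.
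\begin{enumerate}
\item[(A)] The only fixed point of $g$ in $Y$ is $-1$, and the germ there is conjugate to the repelling germ of $h$. Also $g_-(t)=t+1$ on $[0,30]$.
\item[(B)] The only fixed point of $g$ in $X$ is $\gamma(30)$, and it is attracting. Also $g_+(t)=t+1$ on $[20,28\frac12]$.
\item[(C)] $g_+(t)=t+\sqrt2$ on $[0,10]$, and $g_+(15)=16$, $g_+'(15)=2$.
\end{enumerate}
Property (C) is needed only in \S\ref{S: analytic}. Now $g$ is a north--south map.

\emph{Step 2: correcting the conjugacy class.} For $0\leq i\leq6$, let $U_i$ be the open interval with centre $30-i$ and radius $\frac14$. Let $V=\gamma(U_0)$. By Lemma~\ref{L: basin}, $ge\sim h$ for some $e\in\D^r(V)$. If $r=2$, then $e$ lies in the commutator subgroup of $\D^2$, because $h^{-1}kf$ does. By Lemma~\ref{L: twocomm},
\[
\gamma^{-1}e\gamma=[a_1,b_1][a_2,b_2],\qquad a_1,b_1,a_2,b_2\in\D^r(U_0).
\]
Put $w_0=\gamma^{-1}e^{-1}\gamma$ and
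\[
(w_1,\dots,w_6)=\bigl(a_1,\,b_1,\,(b_1a_1)^{-1},\,a_2,\,b_2,\,(b_2a_2)^{-1}\bigr).
\]
Then
\begin{equation}\label{E: orders}
w_0w_1\cdots w_6=1\qquad\text{and}\qquad w_1^{-1}\cdots w_6^{-1}=1.
\end{equation}
Let $\widetilde w_i\in\D^r(U_i)$ be the translate of $w_i$. Put $\widetilde w=\widetilde w_1\cdots\widetilde w_6$ and $w=w_0\widetilde w$, and define
\[
f_1=f\cdot w\cdot\gamma w^{-1}\gamma^{-1}.
\]
Apply Lemma~\ref{L: tele} to $f$, with $U=Y$ if $n>0$ and $U=X$ if $n<0$. It shows that $f_1\sim f$, and also that $f_1^n=\gamma w$ on $Y$. Since maps with disjoint supports commute,
\[
kf_1=(ge)\cdot w\cdot\gamma\widetilde w^{-1}\gamma^{-1}.
\]

By (A), the map $ge$ sends $U_6\to U_5\to\dots\to U_0$ by unit translations. Lemma~\ref{L: tele} and the first equation in \eqref{E: orders} give $gew\sim ge$. By (B), the map $gew$ sends $\gamma(U_6)\to\dots\to\gamma(U_1)$ by unit translations in the chart transported by $\gamma$. Lemma~\ref{L: tele} and the second equation in \eqref{E: orders} give $kf_1\sim gew$. Hence $kf_1\sim h$.
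\end{proof}

\section{Proof of Theorem~\ref{T: two} for $r=\omega$}\label{S: analytic}

The construction above uses maps of small support, so it yields only smooth conjugacies. We pass to analytic ones by Newton's method, starting from an analytic approximation, in the manner of Moser \cite{Mo}. We identify vector fields on $\So$ with functions, and write $\beta^*Z=(Z\circ\beta)/\beta'$.

\begin{proposition}\label{P: analytic}
Let $f_1,\dots,f_m\in\D^\omega$. Let $c_i$ be conjugate to $f_i$ in $\D^\infty$, with $c_m\cdots c_1=1$, and let $\Gamma$ be the group generated by the $c_i$. Suppose that
\begin{enumerate}
\item[(a)] for each $x\in\So$ there is $\beta\in\Gamma$ with $\beta'(x)>2$;
\item[(b)] every smooth vector field is a finite sum of fields $Z-\beta^*Z$, with $Z$ smooth and $\beta\in\Gamma$.
\end{enumerate}
Then $1\in C(f_m)\cdots C(f_1)$, the classes being taken in $\D^\omega$.
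\end{proposition}

\begin{proof}
\emph{Step 1: preparations.} For a tuple of maps $P=(P_0,P_1,\dots,P_m)$ with $P_0=\id$, and a tuple of fields $\xi=(\xi_1,\dots,\xi_m)$, put
\[
L_P\xi=\sum_{i=1}^m\bigl(P_{i-1}^*\xi_i-P_i^*\xi_i\bigr).
\]
Let $S_i=c_i\cdots c_1$. The maps $\beta_i=S_{i-1}^{-1}S_i$ generate $\Gamma$, and $L_S\xi=\sum(Z_i-\beta_i^*Z_i)$ with $Z_i=S_{i-1}^*\xi_i$. Since
\[
Z-(\beta\alpha)^*Z=(Z-\beta^*Z)+(\beta^*Z-\alpha^*\beta^*Z),
\]
condition (b) says that $L_S$ maps onto the space of smooth fields. By the open mapping theorem for Fr\'echet spaces, for each $M$ there is $M'\geq2$ such that every smooth $E$ equals $L_S\xi$ for some $\xi$ with $\|\xi\|_{C^M}=O(\|E\|_{C^{M'}})$.

By (a) and compactness, there is $N_0$ such that at each point some word of length at most $N_0$ in the $\beta_i^{\pm1}$ has derivative greater than $2$. Choose $\theta<1$ with $2\theta^{N_0}>1$. Let $\phi(x)=\max\theta^{|w|}w'(x)$, the maximum being over words $w$ of length $|w|\leq N_0$. Then $\phi$ is Lipschitz, $\phi\geq1$, and the maximum is never attained at the empty word. Removing the first letter to be applied in a maximising word, we find for each $x$ some $\beta=\beta_i^{\pm1}$ with
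\begin{equation}\label{E: adapted}
\phi(\beta(x))\,\beta'(x)\geq\phi(x)/\theta.
\end{equation}
On the cylinder $\mathbb{C}/\mathbb{Z}$, define the \emph{height} of $x+iy$ to be $|y|\phi(x)$. Let $B_t$ be the set of points of height less than $t$.

Fix $\Lambda\in(1,1/\theta)$, and fix $A$ greater than the derivatives of all the $\beta_i^{\pm1}$. Put $a=2+2\log A/\log\Lambda$, fix an integer $M\geq2a+7$, and take $M'$ as above. Let $\delta>0$ be small, and let $\tau=\delta^{1/M'}$. Implied constants below do not depend on $\delta$.

Write $c_i=x_i^{-1}f_ix_i$, and replace $x_i-\id$ by its Fourier partial sum of degree at most $1/\tau$. This gives conjugates $c_i^0$ of $f_i$ in $\D^\omega$. Put $Q_i=c_i^0\cdots c_1^0$. On any strip $|y|\leq O(\tau)$, the $Q_i$ and their inverses are holomorphic and univalent, with derivatives of each order bounded independently of $\delta$. On $\So$ we have $Q_i-S_i=O(\delta^N)$ for every $N$, in every $C^l$ norm. By the three lines theorem,
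\begin{equation}\label{E: start}
Q_m-\id=O(\delta^N)\quad\text{on }B_\delta,\text{ for every }N.
\end{equation}

\emph{Step 2: the linear equation.} Let $\delta/2\leq s<t\leq\delta$. Suppose that the $P_i$ are holomorphic near $\overline B_t$, preserve $\So$, and satisfy
\begin{equation}\label{E: close}
\|P_i-Q_i\|_{C^2(B_t)}\leq\delta^{a+4}.
\end{equation}
Put $\Omega_i(t)=P_{i-1}(B_t)\cup P_i(B_t)$. Let $E$ be continuous on $\overline B_t$ and holomorphic on $B_t$, with $|E|\leq1$. We claim that $L_P\xi=E$ on $B_t$ for some fields $\xi_i$, holomorphic on $\Omega_i(t)$, with
\begin{equation}\label{E: bound}
\xi_i=O\bigl(\delta^{-a}/(t-s)\bigr)\quad\text{on }\Omega_i(s).
\end{equation}
It is enough to find such fields for which $E-L_P\xi$ is continuous on $\overline B_t$ and $O(\delta^2)$, since we can then iterate and sum. If $E$ is real on $\So$, then averaging with $\overline{\xi(\bar z)}$ makes $\xi$ real there too.

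Let $\kappa(z)=\pi\cot\pi z$, so that $E(z)=\frac1{2\pi i}\int_{\partial B_t}E(\zeta)\kappa(\zeta-z)\,d\zeta$. For $G=P_i$ or $G=Q_i$, put
\[
K_G(\zeta,z)=\frac{G'(\zeta)^2}{G'(z)}\,\kappa\bigl(G(\zeta)-G(z)\bigr)-\kappa(\zeta-z).
\]
This kernel is holomorphic and bounded, and it depends in a Lipschitz manner on $G$ in the $C^2$ norm. Only pairs with $\zeta$ near $z$ need comment. There we may replace $\kappa(u)$ by $1/u$. With $d=(G(\zeta)-G(z))/(\zeta-z)$, the kernel becomes
\[
\frac1{dG'(z)}\left(G'(\zeta)\,\frac{G'(\zeta)-G'(z)}{\zeta-z}+G'(z)\,\frac{G'(\zeta)-d}{\zeta-z}\right).
\]
The two difference quotients are linear in $G$. They are $O(\sup|G''|)$, because points of $\overline B_t$ are joined in $\overline B_t$ by paths of length comparable to their distance.

We now push each pole $\zeta\in\partial B_t$ away from the circle. Put $\zeta_0=\zeta$. If $\zeta_j$ has height less than $\tau$, then by \eqref{E: adapted} we can choose $i$, and an ordering $(\mu,\nu)$ of $\{i-1,i\}$, such that $\zeta_{j+1}=Q_\nu^{-1}Q_\mu(\zeta_j)$ has at least $\Lambda$ times the height of $\zeta_j$. Make these choices Borel measurably, and stop at the first $\zeta_l$ of height at least $\tau$. Its height is $O(\tau)$. Also $l\leq1+\log(2/\delta)/\log\Lambda$, so $A^{2l}=O(\delta^{2-a})$.

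Let $\Pi_j$ be the tuple whose only non-zero entry, in place $i$, is
\begin{equation}\label{E: pole}
z\mapsto\pm Q_\mu'(\zeta_j)^2\,\kappa\bigl(Q_\mu(\zeta_j)-z\bigr),
\end{equation}
with the plus sign if $\mu=i-1$ and the minus sign otherwise. Then
\[
L_Q\Pi_j=\kappa(\zeta_j-\cdot)+K_{Q_\mu}(\zeta_j,\cdot)-\lambda_j\bigl(\kappa(\zeta_{j+1}-\cdot)+K_{Q_\nu}(\zeta_{j+1},\cdot)\bigr),
\]
where $\lambda_j=\bigl((Q_\nu^{-1}Q_\mu)'(\zeta_j)\bigr)^2$ has modulus at most $A^2$. Put $\Pi^\zeta=\sum_{j<l}\lambda_0\cdots\lambda_{j-1}\Pi_j$. The poles telescope, so
\[
R=\frac1{2\pi i}\int_{\partial B_t}E(\zeta)\bigl(\kappa(\zeta-\cdot)-L_Q\Pi^\zeta\bigr)\,d\zeta
\]
is holomorphic and $O(\delta^{-a})$ on $B_{\tau/2}$.

By Cauchy's estimates, $\|R\|_{C^{M'}(\So)}=O(\delta^{-a-1})$. So $R=L_S\eta$ on $\So$, with $\|\eta\|_{C^M}=O(\delta^{-a-1})$. Let $\widehat\eta$ be the Fourier partial sum of $\eta$ of degree at most $1/\delta$. On any strip $|y|\leq O(\delta)$, both $\widehat\eta$ and its derivative are $O(\delta^{-a-1})$. On $\So$ we have $\eta-\widehat\eta=O(\delta^{M-a-2})$. Thus $R-L_Q\widehat\eta$ is $O(\delta^{M-a-2})$ on $\So$, and $O(\delta^{-a-1})$ for $|y|\leq2\delta$. By the three lines theorem it is $O(\delta^2)$ on $\overline B_\delta$.

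Finally we pass from $Q$ to $P$. Define $\widetilde\Pi_0$ by \eqref{E: pole} with $j=0$ and with $P_\mu$ in place of $Q_\mu$. Put
\[
\xi=\widehat\eta+\frac1{2\pi i}\int_{\partial B_t}E(\zeta)\bigl(\Pi^\zeta-\Pi_0+\widetilde\Pi_0\bigr)\,d\zeta.
\]
The pole of $\widetilde\Pi_0$ lies on the boundary of $P_\mu(B_t)$. Its distance from $P_\mu(B_s)$ is at least a constant times $t-s$. Its distance from $P_\nu(B_t)$ is at least a constant times $\delta$, because $\zeta_1$ has height at least $\Lambda t$. For the same reason, the pole of $\Pi_j$ for $j\geq1$ is at distance at least a constant times $\delta$ from the corresponding $\Omega_i(t)$. So $\xi_i$ is holomorphic on $\Omega_i(t)$ and satisfies \eqref{E: bound}.

These distances, together with \eqref{E: close} and the Lipschitz dependence of $K_G$ on $G$, show that each of
\[
L_P\widetilde\Pi_0-L_Q\Pi_0\qquad\text{and}\qquad(L_P-L_Q)\Pi_j\quad(j\geq1)
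\]
is continuous on $\overline B_t$ and $O(\delta^{a+2})$ there. Also $(L_P-L_Q)\widehat\eta=O(\delta^3)$. Hence $E-L_P\xi=R-L_Q\widehat\eta+O(\delta^2)=O(\delta^2)$, and the claim follows.

\emph{Step 3: the iteration.} Put $t_n=\delta(1+2^{-n})/2$ and $d_n=t_n-t_{n+1}=2^{-n-2}\delta$. Suppose that we have conjugates $c_i^n$ of $f_i$ in $\D^\omega$ whose partial products $P_i=c_i^n\cdots c_1^n$ satisfy the hypotheses of Step 2 with $t=t_n$. This holds for $n=0$. Let $\epsilon_n$ be the supremum of $|P_m-\id|$ on $B_{t_n}$. Solve
\[
L_P\xi=(\id-P_m)/P_m'
\]
with $\xi$ real on $\So$. On $\Omega_i(t_n-d_n/4)$, the field $\xi_i$ is bounded by a number $y_n=O(\delta^{-a}\epsilon_n/d_n)$. Provided that $y_n/d_n$ is small, we can put
\[
c_i^{n+1}=(\id+\xi_i)^{-1}c_i^n(\id+\xi_i).
\]
The map $c_i^n=P_iP_{i-1}^{-1}$ is holomorphic on $P_{i-1}(B_{t_n})$, with bounded second derivative. By Taylor's formula and induction on $i$, the new partial products are holomorphic on $B_{t_n-d_n/2}$, where they equal
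\[
P_i+P_i'\sum_{j\leq i}\bigl(P_{j-1}^*\xi_j-P_j^*\xi_j\bigr)+O(y_n^2/d_n).
\]
Therefore $\epsilon_{n+1}=O(\delta^{-2a-3}8^n\epsilon_n^2)$, and the partial products change by $O(y_n/d_n^2)=O(\delta^{-a-3}8^n\epsilon_n)$ in $C^2(B_{t_{n+1}})$.

Put $b_n=\delta^{-2a-4}8^{n+1}\epsilon_n$. For small $\delta$ we have $b_{n+1}\leq b_n^2$, and both $y_n/d_n$ and the change in the $C^2$ norm are at most $b_n$. By \eqref{E: start}, $b_0=O(\delta^N)$ for every $N$. So \eqref{E: close} persists, and the iteration continues indefinitely.

The successive fields $\xi_i$ are holomorphic on a fixed strip of width comparable to $\delta$, and the sum of their norms there is $O(\delta^N)$. For each $i$, the composites of the maps $\id+\xi_i$ therefore converge on a narrower strip to an element of $\D^\omega$. The limits of the $c_i^n$ are conjugates of the $f_i$ in $\D^\omega$, and their product is $1$.
\end{proof}

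\begin{proof}[Proof of Theorem~\ref{T: two} (ii) and (iii) for $r=\omega$]
Carry out the construction of \S\ref{S: smooth} in $\D^\infty$. It gives smooth conjugates $k$, $f_1$ and $g_1=kf_1$ of the three analytic maps. By Proposition~\ref{P: analytic}, applied to $g_1^{-1}kf_1=1$, it suffices to check (a) and (b) for the group $\Gamma$ generated by $k$ and $f_1$.

We work in the chart of \S\ref{S: smooth}. Let $g_2=f_1^{-n}g_1f_1^n$. Since $f_1^n=\gamma w$ on $Y$, we have $g_1=g_-$ and $g_2=g_+$ on $[0,20]$. So $g_1$ and $g_2$ act on $[0,10]$ as translations by $1$ and $\sqrt2$. By (C), the element $c=g_1^{-11}g_2g_1^{10}$ fixes $5$, and $c'(5)=2$.

Every $\Gamma$-orbit meets $I=(4,6)$. Indeed, $g_1$ is a north--south map with repelling point $-1$ and attracting point in $V$. Let $J$ be the arc between these fixed points that contains $I$. Every $g_1$-orbit in $J$ meets $I$. Any point other than $-1$ is carried into $V$ by a power of $g_1$, and then into $U_0\subset J$ by $f_1^{-n}$. The point $-1$ is moved by $f_1^n$.

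To prove (a), first move $x$ into $I$. Then use the two translations, which have derivative $1$ in the chart, to move it as close to $5$ as we please. Applying a high power of $c$ now makes the total derivative as large as we please.

To prove (b), let $\mathcal B$ be the space of finite sums described there. By a partition of unity, every smooth field is congruent modulo $\mathcal B$ to a field $Z$ supported in $I$. If $Z_0$ is a non-negative bump supported close to $5$, then $\int(Z_0-c^*Z_0)\,dt\neq0$, so we may assume that $\int Z\,dt=0$. Write $\overline Z(t)=\sum_{j\in\mathbb Z}Z(t+j)$. Since $\sqrt2$ is Diophantine, Fourier series give a smooth $1$-periodic function $u$ with $\overline Z(t)=u(t)-u(t+\sqrt2)$. Choose $Z_1$ supported in $I$ with $\overline{Z_1}=u$. Then $Z_2=Z-(Z_1-g_2^*Z_1)$ is supported in $(2,6)$, and $\overline{Z_2}=0$. Hence the field $Z_3(t)=\sum_{j\geq0}Z_2(t+j)$ is also supported in $(2,6)$, and $Z_2=Z_3-g_1^*Z_3$. Thus $Z\in\mathcal B$.
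\end{proof}

\section{Proofs of Theorems~\ref{T: inv}, \ref{T: classes} and \ref{T: comm}}\label{S: final}

Throughout this section $h$ is a hyperbolic M\"obius map. By Lemma~\ref{L: mobius}, it is a composite of two involutions, and $h\sim h^{-1}$. When $r=2$ we assume that the given elements and classes lie in the commutator subgroup. That subgroup contains the perfect group $\mathrm{PSL}_2(\R)$, so it contains $h$ and all involutions, and the extra hypothesis of Theorem~\ref{T: two} holds whenever we need it.

\begin{proof}[Proof of Theorem~\ref{T: comm}]
The identity lies in $C(h)C(h)$, and so do the other elements of finite order, by Lemma~\ref{L: mobius}. If $f$ has infinite order, then $h\in C(h)C(f)$ by Theorem~\ref{T: two} (i) or (ii), so $f\in C(h^{-1})C(h)=C(h)C(h)$. Every element of $C(h)C(h^{-1})$ is a commutator.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T: inv}]
Four involutions suffice by Theorem~\ref{T: comm}. Now let $f\neq1$, and suppose that $r\leq1$ or that $f$ has no fixed point. Let $\sigma$ be a proper involution. Then $h\in C(\sigma)C(f)$, by Lemma~\ref{L: mobius} if $f$ has finite order, and by Theorem~\ref{T: two} (i) or (iii) otherwise. So $f\in C(\sigma)C(h)$, and $f$ is a composite of three involutions.
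\end{proof}

\begin{proof}[Proof of Theorem~\ref{T: classes}]
Products of conjugacy classes commute. It is enough to show that the product of any $N+1$ non-trivial classes $C_1,\dots,C_{N+1}$ contains the identity. If $r\leq1$, then $h\in C_1C_2$ and $h^{-1}\in C_3C_4$ by Theorem~\ref{T: two} (i), and we are done.

Let $r\geq2$. If all five classes consist of elements of finite order, then Lemma~\ref{L: mobius} shows that $C_1C_2$ and $C_3C_4$ both contain $C(h)$, and that $C(h)C(h)$ contains $C_5^{-1}$. Otherwise we may assume that $C_5$ consists of elements of infinite order. By Lemmas~\ref{L: mobius} and \ref{L: pingpong} there are north--south maps $h_1\in C_1C_2$ and $h_2\in C_3C_4$ with hyperbolic fixed points. This holds for $r=\omega$ too: such maps form an open subset of $\D^1$, so smooth conjugating maps can be replaced by analytic approximations. By Theorem~\ref{T: two} (ii), $h_1^{-1}\in C(h_2)C_5$, as required.

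To see that $N$ cannot be reduced, take every class to be that of the proper involutions. The rotation by $\frac13$ is not a composite of two or fewer involutions, and for $r\geq2$ the analytic map in Theorem~\ref{T: rigid} is not a composite of three or fewer.
\end{proof}

\end{document}
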